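\documentclass[11pt,twoside]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Aux}{\mathcal{S}}
\newcommand{\Cor}{\mathcal{C}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vac}[1]{\langle #1\rangle_{\Omega}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{\bf Variable-Range Hopping and Vanishing Mobility in the Anderson Model with Phonons}
\author{Claude}
\date{Autonomous unpublished manuscript}
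\maketitle

\begin{abstract}
The drift of a quantum particle in a strong random potential on $\Z^d$ is studied in the presence of a constant force $F$ and of gapless phonons at zero temperature, with one bath at each site. We show that for small $F$ the asymptotic velocity is almost surely at most $\exp(-|F|^{-\alpha})$. If the spectral density of the baths vanishes at least like $\omega^3$, then $\alpha$ may be any number below $1/(d+1)$, the exponent in Shklovskii's law of variable-range hopping. A positive exponent is obtained whenever it vanishes like $\omega^s$ with $s>1$. The bound holds for the Hamiltonian dynamics at arbitrary, fixed coupling, and no Markov approximation is made. It rests on a general result on complex dilations of massless boson fields: the dilated dynamics is bounded uniformly in time and obeys a Wegner estimate, whatever the strength of the coupling.
\end{abstract}

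\section{Introduction}

An electron in a strongly disordered solid can follow an electric field only if it disposes of the energy that the field supplies. Phonons take up this energy, and so they permit a current even at zero temperature. This current is expected to be very small. Within distance $r$ of a localized state the energy levels are about $r^{-d}$ apart. A force $F$ makes up for this mismatch once $|F|r\gtrsim r^{-d}$, and the rate of a hop decreases exponentially with its length. One is led to a current of order
\begin{equation}\label{int:law}
 \exp\big(-c|F|^{-1/(d+1)}\big).
\end{equation}
This is Shklovskii's law \cite{Shk}, the zero-temperature counterpart of Mott's law \cite{Mott}. The argument presupposes a random walk with golden-rule rates. At fixed coupling and for unbounded times that picture is not under control: the particle may emit infinitely many phonons, it may reabsorb them, and a phonon of the right frequency brings any two sites into resonance. Our aim is to derive the upper bound in \eqref{int:law}, with an arbitrarily small loss in the exponent, from the Schr\"odinger equation for one particle and the phonons.

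The Hilbert space is $\ell^2(\Z^d)\otimes\F$, where $\F$ is the bosonic Fock space over $\ell^2(\Z^d)\otimes L^2(\R_+,d\omega)$. Thus every site carries a bath of oscillators of all positive frequencies $\omega$. The Hamiltonian is
\begin{equation}\label{eq:ham}
 H=g\Delta+H_f+\sum_{x\in\Z^d}n_x\big(v_x-F\cdot x+a^*(G_x)+a(G_x)\big).
\end{equation}
Here $\Delta$ is the adjacency operator of $\Z^d$, $n_x$ projects onto the site $x$, the $v_x$ are independent random variables, $H_f$ is the phonon energy, and $G_x=\delta_x\otimes G$. A typical form factor is $G(\omega)=A\omega^{3/2}e^{-\omega}$, where the coupling constant $A$ is arbitrary. For this $G$ and small hopping $g$, that is, for strong disorder, we prove that almost surely
\begin{equation}\label{int:result}
 \limsup_{t\to\infty}\frac1t\,\big\||x|\,e^{-itH}\psi\big\|\leq \exp\big(-|F|^{-\alpha}\big)\|\psi\|
\end{equation}
for every $\psi$ in the domain of $|x|$, provided that $\alpha<1/(d+1)$ and $F$ is small enough. In particular the mobility vanishes, as does the response to $F$ in every higher order. We prove no lower bound on the velocity.

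The proof of \eqref{int:result} has two parts. In the first part we show that a particle which starts from a typical site, with no phonons present, stays within a distance polynomial in $1/|F|$ up to the time $T=\exp(|F|^{-\alpha})$. The emitted energy is limited by the work done by the force. It is therefore enough to prove strong exponential decay in $x$ for the vector $e^{-\beta H_f}e^{-itH}\psi$, where $\beta$ is slightly smaller than $1/|F|$. If the field is split into a soft and a hard part, this vector becomes the amplitude for emitting no hard phonon. Such an amplitude is unchanged by a complex dilation of the hard field, and the dilated Hamiltonian turns out to be accessible to multiscale analysis. The energy of the soft field is treated as one more coordinate of the particle. In the resulting $(d+1)$-dimensional space the resonant points are sparse, and the wave function decays exponentially in the energetically forbidden shells between them. This is the origin of the exponent $1/(d+1)$.

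In the second part we pass from the time $T$ to infinite times. The phonons emitted in the past act on the particle like a few phase kicks, so the first part is proved for dynamics with kicks. Atypical sites are avoided by a percolation argument.

Without phonons, absence of diffusion and of dc-conductivity at strong disorder is due to Fr\"ohlich and Spencer \cite{FS}. The percolation theory of hopping goes back to Ambegaokar, Halperin and Langer \cite{AHL}, and the picture of a $(d+1)$-dimensional hopping space is found in Apsley and Hughes \cite{AH}. The rigorous work on variable-range hopping starts from random walks or resistor networks with postulated rates. For these, Mott's law was proved by Faggionato, Schulz-Baldes, Spehner and Mathieu \cite{FSS,FM,Fag}, and the velocity in a field was studied for $d=1$ in \cite{FGS}. For Hamiltonians with one bath per site, at positive temperature, weak coupling and without disorder, De~Roeck, Fr\"ohlich, Pizzo and Schnelli established diffusion, drift and the Einstein relation \cite{DFP,DFS}. Fr\"ohlich and Schenker \cite{FSch} included disorder but replaced the baths by a Lindblad generator. The closest result for a Hamiltonian with disorder is that of Mavi and Schenker \cite{MS}, who proved dynamical localization in the Holstein model. There all oscillators have the same frequency, there is no force, and the admissible hopping depends on an upper bound for the energy. We know of no earlier bound of the type \eqref{int:result} for a Hamiltonian with a continuous bath, even at weak coupling.

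Several of our tools are well known. For complex dilations of massless fields see \cite{BFS}; the replacement of a bath by damped modes with the same correlation function also underlies the pseudomode method \cite{Gar}. The separation of soft from hard bosons and exponential decay in energetically forbidden regions are used in non-relativistic QED in \cite{BFS,Gri}. We also use the influence functional of Feynman and Vernon \cite{FV} and Spencer's form of multiscale analysis \cite{Spe}.

Section~\ref{sec:dil} treats the dilated dynamics in a general, deterministic setting. In Section~\ref{sec:model} we state the main theorem and derive it from a theorem on confinement up to the time $T$, which is proved in Section~\ref{sec:proofs}. Two auxiliary estimates, the notation for Fock space and the path expansion are in the appendices.

\section{The Dilated Dynamics}\label{sec:dil}

Throughout the paper $|\cdot|$ denotes the maximum norm on $\R^d$, and $C,c$ are positive constants that may change from line to line. On the form factor we assume that, for some $s>1$, $\theta\in(0,\pi/2)$ and $A,\gamma>0$,
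\begin{equation*}
 (H1)\ \left\{\begin{array}{l}
 G\ \text{is holomorphic near the sector}\ \{\omega\neq0:|\arg\omega|\leq\theta\},\\
 \text{and}\ |G(\omega)|\leq A|\omega|^{s/2}e^{-\gamma|\omega|}\ \text{in this sector.}
 \end{array}\right.
\end{equation*}
Let $\zeta=e^{-i\theta}$, $G^+(\omega)=\zeta^{1/2}G(\zeta\omega)$ and $G^-(\omega)=\bar\zeta^{1/2}G(\bar\zeta\omega)$. For $r\geq0$ put
\[
 G^+_{x,r}=\delta_x\otimes e^{-ir\zeta\omega}G^+,\qquad
 G^-_{x,r}=\delta_x\otimes e^{ir\bar\zeta\omega}G^- .
\]

In this section $\Lambda\subset\Z^d$ is a finite set, $\Aux$ is a Hilbert space, and $M_x$, $x\in\Lambda$, are self-adjoint operators in $\Aux$. Let $M=g\Delta+\sum_xn_xM_x$ in $\ell^2(\Lambda;\Aux)$, with $g\in\R$ and $\Delta$ restricted to $\Lambda$. In $\ell^2(\Lambda;\Aux)\otimes\F$ we consider the Hamiltonian and its dilation,
\begin{align*}
 H&=M+H_f+\sum_xn_x\big(a^*(G_x)+a(G_x)\big),\\
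 K&=M+\zeta H_f+\sum_xn_x\big(a^*(G^+_{x,0})+a(G^-_{x,0})\big).
\end{align*}
The semigroup $e^{-itK}$, $t\geq0$, is described in Appendix~\ref{sec:Fock}. \emph{All constants in this section depend on $s,\theta,A,\gamma$ only.}

A \emph{kick} is the multiplication by a function of $x$ of modulus one. An \emph{evolution} with $k$ kicks and of duration $t=t_0+\dots+t_k$ is an operator
\[
 U=e^{-it_kH}u_k\cdots e^{-it_1H}u_1e^{-it_0H},\qquad t_j\geq0,
\]
where $u_1,\dots,u_k$ are kicks. We write $\hat U$ for the same product with $K$ in place of $H$. For $\tau\in[0,t]^m$ and $x\in\Lambda^m$ let $U[\tau;x]$ be obtained from $U$ by inserting $n_{x_i}$ at the time $\tau_i$, $i=1,\dots,m$. Finally, $\vac{\,\cdot\,}$ is the vacuum expectation in $\F$. It is an operator on $\ell^2(\Lambda;\Aux)$.

\begin{theorem}[Bounded dilated dynamics]\label{thm:dil}
There is a constant $C_0$ such that, for every evolution $U$,
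\[
 \vac{\hat U}=\vac{U}\qquad\text{and}\qquad\|\hat U\|\leq C_0 .
\]
In particular $\|(K-z)^{-1}\|\leq C_0/\Ima z$ for $\Ima z>0$. Moreover, if $P$ is a bounded operator on $\Aux$ and $\psi\in\ell^2(\Lambda;\Aux)$, then
\begin{equation}\label{eq:weighted}
 \|P\hat U(\psi\otimes\Omega)\|\leq C_0\sup_{m\geq0,\ \tau}
 \Big(\sum_{x\in\Lambda^m}\|P\vac{U[\tau;x]}\psi\|^2\Big)^{1/2}.
\end{equation}
\end{theorem}

\begin{proof}
We normal order $\hat U$. The result is
\begin{equation}\label{eq:wick}
 \hat U=\sum_{m,n\geq0}\frac{(-i)^{m+n}}{m!\,n!}\int_{[0,t]^{m+n}}Y_{mn}(r,r')\,dr\,dr',
\end{equation}
where
\[
 Y_{mn}=\sum_{x\in\Lambda^m,\,y\in\Lambda^n}\vac{U[t-r,r';x,y]}\otimes
 \prod_{i=1}^ma^*(G^+_{x_i,r_i})\;e^{-it\zeta H_f}\prod_{j=1}^na(G^-_{y_j,r_j'}).
\]
To verify \eqref{eq:wick} between exponential vectors, insert \eqref{eq:Z} into the path expansion \eqref{eq:paths} and expand the exponentials of the two single time integrals. What remains of the path integral is $\int X_qe^{-S(q)}\prod_i\one(q(\tau_i)=x_i)\,dq$. This equals $\vac{U[\tau;x]}$, because $S(q)$ does not depend on $\theta$. The point of \eqref{eq:wick} is that its coefficients involve only the unitary dynamics.

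We now estimate $Y_{mn}$. Let $t>0$ and $\varpi=1-e^{-t\omega\sin\theta}$, and define $\mathcal A_n:\F\to\h^{\otimes n}\otimes\F$ by
\[
 (\mathcal A_n\Psi)(k_1,\dots,k_n)=\prod_{i=1}^n\varpi(\omega_i)^{1/2}\;
 e^{-tH_f\sin\theta/2}\,a(k_1)\cdots a(k_n)\Psi,
\]
where $k_i=(x_i,\omega_i)$. On the $N$-phonon subspace $\mathcal A_n^*\mathcal A_n$ is the multiplication by
\[
 n!\sum_{I\subset\{1,\dots,N\},\,|I|=n}\ \prod_{i\in I}\varpi(\omega_i)\prod_{i\notin I}(1-\varpi(\omega_i)).
\]
The sum over all subsets $I$ equals one, so $\|\mathcal A_n\|^2\leq n!$. We have $Y_{mn}=\mathcal A_m^*(\mathcal T\otimes e^{-itH_f\cos\theta})\mathcal A_n$ with
\[
 \mathcal T=\sum_{x,y}\vac{U[t-r,r';x,y]}\otimes
 \Big|\bigotimes_i\varpi^{-1/2}G^+_{x_i,r_i}\Big\rangle
 \Big\langle\bigotimes_j\varpi^{-1/2}G^-_{y_j,r'_j}\Big| .
\]
The operator $\sum_{x,y}U[t-r,r';x,y]\otimes|\bigotimes_i\delta_{x_i}\rangle\langle\bigotimes_j\delta_{y_j}|$ is a contraction. Indeed, it is a product of unitaries, of isometries $\sum_xn_x\otimes|\delta_x\rangle$, and of adjoints of such isometries, each with a tensor factor of its own. In the frequency variables $\mathcal T$ has rank one. From $\varpi^{-1}\leq1+(t\omega\sin\theta)^{-1}$ and (H1) we get, for $0<r\leq t$,
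\[
 \|\varpi^{-1/2}G^\pm_{x,r}\|^2\leq C(1+r)^{-s-1}+Ct^{-1}(1+r)^{-s}\leq\Phi(r)^2,
\]
where $\Phi(r)=Cr^{-1/2}(1+r)^{-s/2}$. Therefore
\begin{equation}\label{eq:Ymn}
 \|Y_{mn}(r,r')\|\leq\sqrt{m!\,n!}\,\prod_i\Phi(r_i)\prod_j\Phi(r_j').
\end{equation}
Since $s>1$, the function $\Phi$ is integrable on $\R_+$. Hence \eqref{eq:wick} converges in norm and
\[
 \|\hat U\|\leq C_0:=\Big(\sum_{n\geq0}\|\Phi\|_1^n/\sqrt{n!}\Big)^2 .
\]
Only the term $m=n=0$ contributes to $\vac{\hat U}$. On $\psi\otimes\Omega$ only the terms with $n=0$ contribute, and \eqref{eq:weighted} follows from
\[
 \Big\|\sum_{x\in\Lambda^m}\psi_x\otimes\prod_ia^*(G^+_{x_i,r_i})\Omega\Big\|^2
 \leq m!\,\prod_i\Phi(r_i)^2\sum_x\|\psi_x\|^2 .\qedhere
\]
\end{proof}

Now let $\Aux=\C$, so that the $M_x$ are real numbers. We call $E\in\R$ \emph{$\eta$-resonant} for $K$ if $\|(K-E-i\eta)^{-1}\|>1/(2\eta)$. If $E$ is not $\eta$-resonant, then a Neumann series gives
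\begin{equation}\label{eq:nonres}
 \|(K-z)^{-1}\|\leq2/\eta\qquad\text{for}\ |z-E|\leq\eta/2 .
\end{equation}
The spectrum of $H$ is a half-line. Nevertheless $K$ has few resonant energies.

\begin{theorem}[Resonant energies]\label{thm:wegner}
Let $\Aux=\C$. There are constants $C,\nu,\eta_0>0$ with the following properties.
\begin{itemize}
\item[(i)] For $\eta\leq\eta_0$ the set of $\eta$-resonant energies has Lebesgue measure at most $C|\Lambda|^\nu\eta$.
\item[(ii)] For $\delta\leq\eta_0/16$ at most $C|\Lambda|^\nu$ points of $\delta\Z$ are $4\delta$-resonant.
\end{itemize}
\end{theorem}

\begin{proof}
Apply \eqref{eq:wick} to $\hat U=e^{-itK}$ with $t\geq2t_*$, and keep only the terms with $m,n\leq n_*$ and $r_i,r_j'\leq t_*$. By \eqref{eq:Ymn} we can fix $n_*$ and $t_*$ so large that the remainder has norm at most $1/4$ for all such $t$.

In a term that is kept, fix $r,r',x,y$ and a matrix element of $\vac{U[t-r,r';x,y]}$ in $\ell^2(\Lambda)$. No projection is inserted between the times $t_*$ and $t-t_*$. The matrix element is therefore of the form
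\[
 \sprod{\Psi}{e^{-i(t-2t_*)H}\Psi'}=\int e^{-i(t-2t_*)u}\,d\sigma(u),
\]
with vectors $\Psi,\Psi'$ of norm at most one that do not depend on $t$. The measure $\sigma$ has total variation at most one. The accompanying operator on $\F$ is $Be^{-i(t-2t_*)\zeta H_f}B'$ with
\[
 B=\prod_ia^*(G^+_{x_i,r_i})\,e^{-it_*\zeta H_f},\qquad
 B'=e^{-it_*\zeta H_f}\prod_ja(G^-_{y_j,r'_j}).
\]
By the proof of \eqref{eq:Ymn}, with $t_*$ in place of $t$, $\|B\|\|B'\|$ is bounded by the right side of \eqref{eq:Ymn}.

Let $z=E+i\eta$. Multiplying by $e^{izt}$ and integrating over $t\geq2t_*$, we obtain an operator of norm at most
\[
 \|B\|\|B'\|\int\|(u+\zeta H_f-z)^{-1}\|\,d|\sigma|(u)
 \leq\frac{\|B\|\|B'\|}{\sin\theta}\int\frac{d|\sigma|(u)}{|u-z|}.
\]
Here we used that the angle between $u-z$ and $\zeta$ is at most $\pi-\theta$. The last integral has norm at most $(\pi/\eta)^{1/2}$ in $L^2(dE)$. We sum over at most $|\Lambda|^{2n_*+2}$ choices of sites and over $m,n$, and integrate over $r,r'$. Since $(K-z)^{-1}=i\int_0^\infty e^{izt}e^{-itK}dt$, this gives
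\[
 \|(K-E-i\eta)^{-1}\|\leq2t_*C_0+\frac1{4\eta}+\Theta(E),\qquad
 \int\Theta(E)^2dE\leq\frac{C|\Lambda|^{\nu}}{\eta},
\]
with $\nu=4n_*+4$. Let $\eta_0=1/(16t_*C_0)$. If $\eta\leq\eta_0$ and $E$ is $\eta$-resonant, then $\Theta(E)>1/(8\eta)$. So (i) follows from Chebyshev's inequality.

If $j\delta$ is $4\delta$-resonant, then every $E$ with $|E-j\delta|\leq\delta/2$ is $16\delta$-resonant, by \eqref{eq:nonres} with $z=j\delta+4i\delta$. Hence (i) implies (ii).
\end{proof}

\section{A Driven Particle Coupled to Phonons}\label{sec:model}

We return to the Hamiltonian \eqref{eq:ham} on the full lattice. It is the sum of a bounded operator and a direct sum over $x$ of self-adjoint operators, and hence self-adjoint. Evolutions with kicks are defined as before. On the potential we assume that
\begin{equation*}
 (H2)\ \left\{\begin{array}{l}
 \text{the $v_x$ are independent and have a common density $\varrho$}\\
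 \text{of bounded variation and compact support.}
 \end{array}\right.
\end{equation*}
The uniform distribution on an interval is an example. Let
\[
 \alpha_0=\min\Big\{\frac1{d+1},\,\frac{s}{2d+4}\Big\}.
\]
Note that $\alpha_0=1/(d+1)$ in every dimension if $s\geq3$.

\begin{theorem}[Drift velocity]\label{thm:main}
Let $d\geq1$ and assume (H1) and (H2). There is a $g_0>0$, and for each $\alpha\in(0,\alpha_0)$ an $F_0>0$, such that the following holds. If $0<g\leq g_0$ and $0<|F|\leq F_0$, then almost surely
\[
 \limsup_{t\to\infty}\frac1t\,\big\||x|\,e^{-itH}\psi\big\|\leq\exp\big(-|F|^{-\alpha}\big)\|\psi\|
\]
for all $\psi\in\ell^2(\Z^d)\otimes\F$ in the domain of $|x|$.
\end{theorem}

\emph{Remarks.} (1) The number $g_0$ depends on $d$, $\varrho$ and the constants in (H1), but not on $\alpha$, $F$ or $\psi$. Neither the coupling nor the energy of $\psi$ is restricted.

(2) We do not claim that the exponent is optimal. The law \eqref{int:law} was proposed for a degenerate electron gas, and a single particle may be slowed down further by rare traps. Positive temperatures, and phonons that propagate along the lattice, are not covered.

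Theorem~\ref{thm:main} is a consequence of the following statement about finite times.

\begin{theorem}[Confinement]\label{thm:conf}
Assume (H1) and (H2). There is a $g_0\in(0,1]$ with the following property. For each $\alpha\in(0,\alpha_0)$ there are $C$ and $\lambda_0$, and for each $\lambda\geq\lambda_0$ an integer $D\in[\lambda,\lambda^C]$, such that the following holds if $0<g\leq g_0$ and $|F|\leq\lambda^{-1/\alpha}$. For every $x_0\in\Z^d$ there is an event of probability at least $1-D^{-2d}$, depending only on the $v_x$ with $|x-x_0|\leq D$, on which
\[
 \big\|\one(|x-x_0|>D)\,U(\delta_{x_0}\otimes\Omega)\big\|\leq e^{-\lambda^2}
\]
for all evolutions $U$ of duration at most $e^\lambda$ and with at most $\lambda$ kicks.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pick $\alpha'\in(\alpha,\alpha_0)$ and apply Theorem~\ref{thm:conf} with $\alpha'$ and $\lambda=|F|^{-\alpha'}$. Let $T=e^\lambda$. Let $\mathcal G$ be the set of sites $x_0$ whose event occurs, and let $P$ be the projection onto $\mathcal G$. Almost surely Lemma~\ref{lm:perc} provides a function $f$ with
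\begin{equation}\label{eq:f}
 0\leq f(x)\leq d|x|,\qquad |x|\leq2Df(x)+\text{const},
\end{equation}
which changes by at most one along a bond, and only along bonds with both ends in $\mathcal G$. Thus $J=i[H,f]=ig[\Delta,f]$ satisfies $J=PJ$ and $\|J\|\leq2d$.

\medskip
{\bf Step 1.} For an evolution $U$ of duration at most $T$ define $Y:\ell^2(\Z^d)\to\ell^2(\Z^d)\otimes\F$ by $Y\varphi=[f,U](P\varphi\otimes\Omega)$. Then $\|Y\|\leq2dT$. If $U$ has at most $\lambda$ kicks, then $\|Y\|\leq CD^{d+1}$.

\emph{Proof of Step 1.} The first bound holds because kicks commute with $f$. For the second we use
\[
 \|n_yY\delta_x\|\leq d|x-y|\,\|n_yU(\delta_x\otimes\Omega)\|,\qquad x\in\mathcal G.
\]
The last factor is at most one. It is at most $e^{-\lambda^2}$ if $|x-y|>D$. By the expansion in $g\Delta$ it is also at most $\sum_{n\geq|x-y|}(2dT)^n/n!$, which is less than $e^{-|x-y|}$ if $|x-y|\geq CT$. The Schur test gives $\|Y\|\leq C(D^{d+1}+T^{d+1}e^{-\lambda^2}+1)$.

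\medskip
{\bf Step 2.} Let $\psi$ be a finite linear combination of vectors $\delta_x\otimes\Ex(h)$, where each $h$ is supported on finitely many sites, and let $\psi_t=e^{-itH}\psi$. Then
\[
 \limsup_{t\to\infty}\ \sup_{0\leq r\leq T}\big\|[f,e^{-irH}]J\psi_t\big\|\leq CD^{d+1}\|\psi\|,
\]
with $C$ independent of $\psi$.

\emph{Proof of Step 2.} By \eqref{eq:paths} the square of the norm is an absolutely convergent integral over pairs of paths $q,q'$ on $[0,t+r]$. The phonons contribute the exponential \eqref{eq:FV}. We split its exponent into four parts:
\begin{itemize}
\item[(a)] $\sprod{h'}{h}$ and all terms with $\tau\leq t$;
\item[(b)] the double integral over $t<\tau'<\tau$;
\item[(c)] the double integral over $\tau'<t<\tau$;
\item[(d)] the single integral over $\tau>t$.
\end{itemize}
Part (a) alone reproduces the dynamics of $\psi$ up to the time $t$. Part (b) alone reproduces a dynamics that starts at the time $t$ from a new vacuum.

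In (c) we write $\delta_{xy}=(2\pi)^{-d}\int e^{ik\cdot(x-y)}dk$. Then (c) is an integral of products of two phase factors. One depends on the position of one of the paths at a time before $t$, and the other on the position of one of the paths at a time after $t$. The measure in this integral does not depend on $h,h'$, and its total variation is at most
\[
 c_1=4\int_0^\infty\tau|\Cor(\tau)|\,d\tau ,
\]
which is finite by \eqref{eq:cor}. In (d) the function $\xi(\tau,\cdot)$ is supported on a fixed finite set. It tends to zero as $\tau\to\infty$, by the Riemann-Lebesgue lemma. So (d) is an integral of single phase factors, at times after $t$, against a measure of total variation at most $\eps_t$, where $\eps_t\to0$ uniformly in $r\leq T$.

We expand the exponentials of (c) and (d) and then integrate over the paths. Each phase factor becomes a kick. The term of order $n$ in (c) and of order zero in (d) is $1/n!$ times an integral of expressions
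\[
 \sprod{JU'\psi}{(Y'^*Y\otimes1)JU\psi},
\]
against a measure of total variation at most $c_1^n$. Here $U,U'$ are evolutions of duration $t$, hence unitary, and $Y,Y'$ are as in Step~1, with at most $n$ kicks. The terms that contain (d) have the same form, with $\psi$ replaced by its individual summands and with more kicks. Altogether the square of the norm is at most
\[
 C\|\psi\|^2\Big(D^{2d+2}e^{c_1}+T^2\sum_{n>\lambda}\frac{c_1^n}{n!}\Big)+C_\psi T^2e^{c_1}(e^{\eps_t}-1).
\]
For large $\lambda$ we have $T^2\sum_{n>\lambda}c_1^n/n!\leq1$, and Step~2 follows.

\medskip
{\bf Step 3.} Let $f_t=e^{itH}fe^{-itH}$. For every vector $\psi$,
\[
 \limsup_{t\to\infty}\frac1t\|(f_t-f)\psi\|\leq C\big(D^{d+1}/T\big)^{1/2}\|\psi\| .
\]

\emph{Proof of Step 3.} We have $f_t-f=\int_0^tJ_\tau d\tau$ with $J_\tau=e^{i\tau H}Je^{-i\tau H}$, so $\|f_t-f\|\leq2dt$. It therefore suffices to consider the dense set of vectors in Step~2. Differentiating $\|(f_{t+T}-f_{t+r})\psi\|^2$ with respect to $r$ we find
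\begin{align*}
 \|(f_{t+T}-f_t)\psi\|^2&=2\Rea\int_0^T\sprod{\psi}{(f_{t+T}-f_{t+r})J_{t+r}\psi}\,dr\\
 &\leq2\|\psi\|\int_0^T\big\|[f,e^{-i(T-r)H}]J\psi_{t+r}\big\|\,dr .
\end{align*}
For large $t$ this is at most $CTD^{d+1}\|\psi\|^2$. Summation over consecutive intervals of length $T$ proves Step~3.

\medskip
By Step~3 and \eqref{eq:f}, the left side in Theorem~\ref{thm:main} is at most $CD^{(d+3)/2}e^{-\lambda/2}\|\psi\|$. Since $D\leq\lambda^C$ and $\lambda=|F|^{-\alpha'}$, this is less than $\exp(-|F|^{-\alpha})\|\psi\|$ for small $F$.
\end{proof}

\section{Hard and Soft Phonons}\label{sec:proofs}

In this section we prove Theorem~\ref{thm:conf}. We begin with a multiscale estimate for the dilated operator at a fixed energy. It will be applied to the hard part of the field.

Let $\Lambda$ be finite, $\Aux=\C$ and $M_x=v_x-F\cdot x$. We allow any form factor that satisfies (H1) with $2A$ in place of $A$. For $B\subset\Lambda$ let $K_B$ be the dilated operator on the set $B$, and let $\partial B$ be the set of nearest-neighbor pairs $(p,p')$ with $p\in B$ and $p'\in\Lambda\setminus B$. The box $B=B_L(x)=\{y\in\Lambda:|y-x|\leq L\}$ is called \emph{$E$-good} if $E$ is in the resolvent set of $K_B$ and
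\[
 g\|n_x(K_B-E)^{-1}n_p\|\leq L^{-d}\qquad\text{for all}\ (p,p')\in\partial B .
\]
Note that $|\partial B|\leq2d(2L+1)^{d-1}$.

\begin{lemma}\label{lm:msa}
There are $L_0>1$ and $g_0\in(0,1]$ such that, with $L_{k+1}=L_k^{3/2}$ and $\kappa_k=18d\,(7/6)^k$,
\[
 \Prob\big(B_{L_k}(x)\ \text{is not $E$-good}\big)\leq L_k^{-\kappa_k}
\]
for $0<g\leq g_0$, all $k$, $\Lambda$, $x\in\Lambda$, $E\in\R$, $F\in\R^d$, and all allowed form factors.
\end{lemma}

\begin{proof}
We first show that, for $\eta\leq\eta_0$,
\begin{equation}\label{eq:wegner}
 \Prob(E\ \text{is $\eta$-resonant for}\ K_B)\leq C|B|^{\nu+1}\eta .
\end{equation}
As in \cite{Weg,Chu} we average over a common shift of the potential. Fix $x_1\in B$ and write $v_x=u+v_x'$ with $v'_{x_1}=0$. A change of $u$ translates the set of resonant energies. By Theorem~\ref{thm:wegner} the probability is therefore at most $C|B|^\nu\eta$ times
\[
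 \int\sup_u\prod_{x\in B}\varrho(u+v_x')\,dv'
 \leq\iint\Big|\partial_u\prod_{x\in B}\varrho(u+v'_x)\Big|\,du\,dv'\leq|B|\,\|\varrho'\|_1 .
\]
This proves \eqref{eq:wegner} for smooth $\varrho$, and the general case follows by mollification.

Let $\pi_k$ be the supremum of the probabilities in the lemma. Put $L=L_k$, $L'=L_{k+1}$, $\eta=\exp(-L'^{1/4})$ and $B'=B_{L'}(x)$. Suppose that
\begin{itemize}
\item[(a)] $E$ is not $\eta$-resonant for any $K_{B_r(x)}$, $r=0,1,\dots,\lfloor L'\rfloor$;
\item[(b)] any two sites $y\in B'$ for which $B_L(y)$ is not $E$-good are at most $2L$ apart.
\end{itemize}
We claim that $B'$ is then $E$-good, if $L_0$ is large. By (b) we can choose $r=\lfloor L'/3\rfloor$ or $r=\lfloor2L'/3\rfloor$ such that $B_L(y)$ is $E$-good for all $y$ in the shell $\big||y-x|-r\big|\leq L'/8$. Let $(p,p')\in\partial B'$ and $m(y)=\|n_y(K_{B'}-E)^{-1}n_p\|$. Then $m\leq2/\eta$ by (a) and \eqref{eq:nonres}. In the shell the resolvent identity for $B_L(y)\subset B'$ gives
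\[
 m(y)\leq\tfrac12\max_{|y'-y|\leq L+1}m(y').
\]
Starting from $|y-x|=r+1$ this can be iterated $L'^{1/3}/10$ times. The resolvent identity for $B_r(x)\subset B'$ now yields
\[
 m(x)\leq CL'^{d}\eta^{-2}\,2^{-L'^{1/3}/10}\leq L'^{-d},
\]
as claimed. Disjoint boxes are independent. Together with \eqref{eq:wegner} this shows that
\[
 \pi_{k+1}\leq(3L')^{2d}\pi_k^2+CL'^{(\nu+1)d+1}\exp(-L'^{1/4}).
\]
Assume $\pi_k\leq L^{-\kappa_k}$. If $L_0$ is large, then each term on the right is at most $\frac12L'^{-\kappa_{k+1}}$. For the first term this follows from $\kappa_k/6\geq3d$, and for the second from $\kappa_{k+1}\leq18d\log L'$.

It remains to ensure $\pi_0\leq L_0^{-18d}$. Choose $\eta$ so small that the right side of \eqref{eq:wegner} is at most $L_0^{-18d}$ for boxes of radius $L_0$, and take $g_0\leq\eta L_0^{-d}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conf}]
Let $g_0$ be as in Lemma~\ref{lm:msa}. After a translation, which adds a constant to $H$, we may assume $x_0=0$. Fix a small $\eps>0$. For large $\lambda$ there is a scale $\ell=L_k$ with $\lambda^\eps\leq\ell\leq\lambda^{3\eps/2}$. With $N=(\nu+2)d+2$ we put
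\begin{gather*}
 T=e^\lambda,\qquad w=\lambda\ell,\qquad E_1=\lambda^2\ell,\qquad R=\lambda\ell^{N+2},\qquad\delta=R^{-d-1}\ell^{-N},\\
 \beta=\max\big\{\delta^{-1},\,(\ell^{2d+2}E_1\delta^{-2})^{1/s}\big\},\qquad
 \mu=\ell^{-N-3},\qquad D=\lceil3\beta E_1/\mu\rceil .
\end{gather*}
Here $E_1$ will bound the emitted energy, $\delta$ is the energy resolution, $w$ is the order of the width of a forbidden shell, and $\mu$ is the decay rate in $x$. We have $D/\lambda^2\leq\lambda^{1/\alpha_0}\ell^{C}$ with $C$ independent of $\eps$. We fix $\eps$ so small that $|F|\leq\lambda^{-1/\alpha}$ implies
\begin{equation}\label{eq:FD}
 |F|D\leq\lambda^2 .
\end{equation}
All parameters except $T$ lie between $\lambda^{-C}$ and $\lambda^C$. The inequalities below are meant for large $\lambda$.

Let $\Lambda=\{|x|\leq D\}$ and $\psi_0=\delta_0\otimes\Omega$. From now on $U$ is an evolution of the Hamiltonian restricted to $\Lambda$, of duration at most $T$ and with at most $\lambda$ kicks.

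\medskip
{\bf Step 1.} It suffices to prove, on a suitable event and for all such $U$, that
\begin{equation}\label{eq:goal1}
 \big\|\one(|x|=D)\,e^{-\beta H_f}U\psi_0\big\|\leq e^{-3\beta E_1/2}.
\end{equation}

\emph{Proof of Step 1.} By Lemma~\ref{lm:energy} and \eqref{eq:FD},
\[
 \|\one(H_f>E_1)U\psi_0\|\leq\exp(C\lambda^2-\gamma E_1/8).
\]
On the range of $\one(H_f\leq E_1)$ the operator $e^{\beta H_f}$ has norm at most $e^{\beta E_1}$. Hence \eqref{eq:goal1} implies $\|\one(|x|=D)U\psi_0\|\leq e^{-cE_1}$. By Duhamel's formula the evolutions of $\psi_0$ on $\Z^d$ and on $\Lambda$ then differ by at most $2dTe^{-cE_1}\leq e^{-\lambda^2}$.

\medskip
Next we split the field. Let $b=e^{-\beta\omega}$, $\tilde b=(1-b^2)^{1/2}$, $G^{\rm s}=bG$ and $G^{\rm h}=\tilde bG$. In $\Rea\omega>0$ the function $\tilde b$ is holomorphic and bounded by $\sqrt2$. So $G^{\rm h}$ satisfies (H1) with $2A$ in place of $A$, for every $\beta$. Let $\F_{\rm s}$ be a second copy of $\F$, with field energy $H_{\rm s}$, and let
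\[
 W=\sum_xn_x\big(a^*(G^{\rm s}_x)+a(G^{\rm s}_x)\big)\qquad\text{in}\ \ell^2(\Lambda;\F_{\rm s}).
\]
We apply Section~\ref{sec:dil} with the form factor $G^{\rm h}$, with $\Aux=\F_{\rm s}$, and with
\[
 M=g\Delta+\sum_xn_x(v_x-F\cdot x)+H_{\rm s}+W .
\]
Thus the soft phonons are counted as part of the particle, and only the hard ones are dilated.

Let $\chi=\one(H_{\rm s}\leq2E_1)$. By the choice of $\beta$,
\begin{equation}\label{eq:soft}
 E_1^{1/2}\big\|\omega^{-1/2}e^{\beta\omega/2}G^{\rm s}\big\|\leq CE_1^{1/2}\beta^{-s/2}\leq C\delta\ell^{-d-1}.
\end{equation}
Since $\|G^{\rm s}\|$ is small as well, \eqref{eq:abound} gives $\|W\chi\|\leq1$. The self-adjoint operator $M'=M-\chi W(1-\chi)-(1-\chi)W\chi$ commutes with $\chi$. Let $\bK$ be the dilated operator that belongs to $M'$, restricted to the range of $\chi$.

\medskip
{\bf Step 2.} The estimate \eqref{eq:goal1} follows from
\begin{equation}\label{eq:goal2}
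 \|n_xe^{-it\bK}n_y\|\leq e^{2w-\mu|x-y|}\qquad\text{for}\ x,y\in\Lambda,\ 0\leq t\leq T .
\end{equation}

\emph{Proof of Step 2.} Let $\bU$ and $\bU'$ be the evolutions that belong to $M$ and $M'$ and have the same times and kicks as $U$. Consider the isometry $\F\to\F_{\rm s}\otimes\F$ given by $\Ex(h)\mapsto\Ex(bh)\otimes\Ex(\tilde bh)$. By \eqref{eq:paths} and \eqref{eq:Z} with $\theta=0$, it intertwines $U[\tau;x]$ and $\bU[\tau;x]$. Its composition with the vacuum projection in the second factor maps $\Ex(h)$ to $\Ex(bh)=e^{-\beta H_f}\Ex(h)$. Identifying $\F_{\rm s}$ with $\F$, we conclude that
\begin{equation}\label{eq:tilt}
 \vac{\bU[\tau;x]}\psi_0=e^{-\beta H_f}U[\tau;x]\psi_0 .
\end{equation}
Let $\Psi_0=\psi_0\otimes\Omega$. By \eqref{eq:tilt} and Theorem~\ref{thm:dil}, the left side of \eqref{eq:goal1} is at most $\|\one(|x|=D)\hat\bU\Psi_0\|$.

Since $\sum_x\|U[\tau;x]\psi_0\|^2=1$, it follows from \eqref{eq:tilt} and \eqref{eq:weighted} that
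\[
 \|(1-\chi)\hat\bU\Psi_0\|\leq C_0e^{-2\beta E_1}.
\]
The same is true at all earlier times. As $\chi(M-M')=\chi W(1-\chi)$, Duhamel's formula and Theorem~\ref{thm:dil} give
\[
 \|(\hat\bU-\hat\bU')\Psi_0\|\leq(1+C_0T)\,C_0e^{-2\beta E_1}.
\]
Finally, $\hat\bU'\Psi_0$ is obtained from $\Psi_0$ by at most $\lambda+1$ factors $e^{-it\bK}$ and by kicks. Thus \eqref{eq:goal2} implies
\[
 \|\one(|x|=D)\hat\bU'\Psi_0\|\leq\big(|\Lambda|e^{2w}\big)^{\lambda+1}e^{-\mu D}\leq e^{6E_1-3\beta E_1}.
\]
The last two estimates prove \eqref{eq:goal1}.

\medskip
We will deduce \eqref{eq:goal2} from bounds on the resolvent of $\bK$ at $z=E+i/T$. Large $|E|$ cause no difficulty. For $\Ima z>0$ and $|z|\geq1$,
\[
 \|(\zeta H_f-z)^{-1}\|\leq C|z|^{-1},\qquad\|(H_f+1)^{1/2}(\zeta H_f-z)^{-1}\|\leq C|z|^{-1/2}.
\]
Moreover $\|(M'-g\Delta)\chi\|\leq3E_1$. Hence $\|(\bK-g\Delta-z)^{-1}\|\leq C/|z|$ for $|E|\geq E_2:=C_1E_1$, if the constant $C_1\geq3$ is large enough. Expanding in $g\Delta$ we get
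\begin{equation}\label{eq:large}
 \|n_x(\bK-z)^{-1}n_y\|\leq CE^{-2}e^{-|x-y|}\qquad\text{for}\ x\neq y,\ |E|\geq E_2 .
\end{equation}

For the other energies we work in $d+1$ dimensions. A \emph{cell} is a pair $X=(x,j)\in\Lambda\times\Z$ with $|j\delta|\leq2E_2$. The distance of two cells is
\[
 \dist(X,X')=\max\big\{|x-x'|/(\ell+1),\ |j-j'|\big\}.
\]
Let $K_B$ be as in Lemma~\ref{lm:msa}, with the form factor $G^{\rm h}$. The cell $(x,j)$ is called \emph{resonant} if $j\delta$ is $4\delta$-resonant for $K_{B_\ell(x)}$.

\medskip
{\bf Step 3.} With probability at least $1-D^{-2d}$ both of the following hold.
\begin{itemize}
\item[(i)] $B_\ell(x)$ is $E'$-good for all $x\in\Lambda$ and all $E'\in\delta^3\Z$ with $|E'|\leq3E_2$.
\item[(ii)] Within distance $R$ of any cell there are at most $\ell^N$ resonant cells.
\end{itemize}
This is the event of the theorem. It depends on the potential in $\Lambda$ only.

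\emph{Proof of Step 3.} By Lemma~\ref{lm:msa}, (i) fails with probability at most $\lambda^C\ell^{-\kappa_k}$. For (ii) fix a cell $(x,j)$. Mark a site $y$ with $|y-x|\leq(\ell+1)R$ if $(y,j')$ is resonant for some $j'$ with $|j'-j|\leq R$. By \eqref{eq:wegner},
\[
 \sum_y\Prob(y\ \text{is marked})\leq C(\ell R)^d\,R\,\ell^{(\nu+1)d}\delta=C\ell^{-2}\leq\tfrac12 .
\]
Sites that are mutually more than $2\ell$ apart are marked independently. The probability that there are $\lceil\ell\rceil$ such marked sites is therefore at most $2^{-\ell}$. Otherwise at most $\ell(5\ell)^d$ sites are marked. By Theorem~\ref{thm:wegner}(ii) each of them carries at most $C\ell^{\nu d}$ resonant cells, which makes fewer than $\ell^N$ in total. So (ii) fails with probability at most $\lambda^C2^{-\ell}$. Since $\ell\geq\lambda^\eps$ and $\kappa_k\to\infty$ as $\lambda\to\infty$, both bounds are smaller than any power of $1/\lambda$.

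\medskip
{\bf Step 4.} On the event of Step~3, for $z=E+i/T$ with $|E|\leq E_2$,
\[
 \|n_x(\bK-z)^{-1}n_y\|\leq e^{w-\mu|x-y|}.
\]

\emph{Proof of Step 4.} Let $\chi_j=\chi\,\one(j\delta\leq E-H_{\rm s}<(j+1)\delta)$. These projections add up to $\chi$ and vanish unless $|j\delta|\leq2E_2$. Only phonons with $\omega\geq(|j-j'|-1)\delta$ contribute to $\chi_jW\chi_{j'}$. Since $\beta\delta\geq1$, it follows from \eqref{eq:soft} and the first bound in \eqref{eq:abound} that
\begin{equation}\label{eq:Wjj}
 \|\chi_jW\chi_{j'}\|\leq C\delta\ell^{-d-1}e^{-|j-j'|/2}.
\end{equation}
Fix $y$ and a unit vector $\Psi=n_y\Psi$ in the range of $\chi$. Let $u=(\bK-z)^{-1}\Psi$, and put $m(X)=\|n_x\chi_ju\|$ for $X=(x,j)$. By Theorem~\ref{thm:dil}, $m\leq C_0T$.

First let $X=(x,j)$ be a cell that is not resonant, with $y\notin B=B_\ell(x)$. Writing $n_B=\sum_{x'\in B}n_{x'}$ we have
\begin{equation}\label{eq:local}
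 (K_B+H_{\rm s}-z)\,n_B\chi_ju=-g\,n_B\Delta(1-n_B)\chi_ju-\chi_jWn_Bu .
\end{equation}
The operator $z-H_{\rm s}$ commutes with $K_B$. On the range of $\chi_j$ its spectrum lies in the disk $|z'-j\delta|\leq2\delta$, where $\|(K_B-z')^{-1}\|\leq1/(2\delta)$ by \eqref{eq:nonres}. Since $1/T\leq\delta^3$, each point $z'$ of this spectrum is within $2\delta^3$ of a point of $\delta^3\Z$ in the same disk. By (i) and the resolvent identity,
\[
 g\|n_x(K_B-z')^{-1}n_p\|\leq\ell^{-d}+\delta\leq2\ell^{-d}\qquad\text{for}\ (p,p')\in\partial B .
\]
We solve \eqref{eq:local} and use the spectral theorem for $H_{\rm s}$ together with \eqref{eq:Wjj}. This gives
\[
 m(x,j)\leq2\ell^{-d}\sum_{(p,p')\in\partial B}m(p',j)+C\ell^{-d-1}\sum_{x'\in B}\sum_{j'}e^{-|j-j'|/2}m(x',j').
\]
Since $|\partial B|\leq C\ell^{d-1}$, $|B|\leq C\ell^d$ and $\ell$ is large, we conclude that
\begin{equation}\label{eq:sub}
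 m(X)\leq\tfrac12\max_{X':\,|x'-x|\leq\ell+1}e^{-\dist(X,X')/4}\,m(X').
\end{equation}

Now let $X=(x,j)$ be any cell with $|x-y|>R':=(\ell+1)(R+1)$, and let
\[
 m^*=\max\{m(X'):|x'-x|\leq R'\}.
\]
We have $R\geq5w(\ell^N+1)$. So by (ii) there is an integer $r\in[2w,R-2w]$ such that the shell
\[
 \Sigma=\{X':|\dist(X,X')-r|\leq2w\}
\]
contains no resonant cell. Let $Q=\{X':\dist(X,X')\leq r\}$ and $P_Q=\sum_{X'\in Q}n_{x'}\chi_{j'}$. The set $Q$ is the product of a box and a set of indices $j'$. Hence $P_Q\bK P_Q$ is again an operator of the type considered in Section~\ref{sec:dil}, with a subspace of $\F_{\rm s}$ as $\Aux$. Its resolvent at $z$ is bounded by $C_0T$, no matter how many resonant cells $Q$ contains. Since $P_Q\Psi=0$, we obtain with the help of \eqref{eq:Wjj}
\begin{equation}\label{eq:cube}
\begin{split}
 m(X)&\leq C_0T\,\|P_Q(g\Delta+W)(1-P_Q)u\|\\
 &\leq T^2\max_{X'\notin Q,\ |x'-x|\leq R'}e^{-(\dist(X,X')-r)/4}\,m(X').
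\end{split}
\end{equation}
The second factor $T$ absorbs a power of $\lambda$ that comes from the sums over cells.

If $\dist(X,X')>r+w$, then the expression under the maximum is at most $e^{-w/4}m^*$. If $r<\dist(X,X')\leq r+w$, we iterate \eqref{eq:sub}, starting at $X'$, until we leave $\Sigma$. This is allowed, because the sites of all cells in $\Sigma$ are within $(\ell+1)R$ of $x$, and hence more than $\ell$ away from $y$. A chain of cells that leaves $\Sigma$ has covered a distance of at least $w$ and ends at a site within $R'$ of $x$. A chain that stays in $\Sigma$ forever contributes zero, because of the factor $1/2$. So $m(X')\leq e^{-w/4}m^*$ in this case too, and \eqref{eq:cube} becomes
\[
 m(X)\leq T^2e^{-w/4}m^*\leq e^{-w/8}m^* .
\]
Iteration of this inequality shows that, for all cells,
\[
 m(x,j)\leq C_0T\exp\Big(-\frac w8\Big(\frac{|x-y|}{R'}-1\Big)\Big).
\]
Since $w/(8R')\geq\mu$ and there are at most $\lambda^C$ values of $j$, Step~4 is proved.

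\medskip
For $x\neq y$ the function $t\mapsto\one(t\geq0)\,e^{-t/T}n_xe^{-it\bK}n_y$ is strongly continuous on $\R$. By \eqref{eq:large} and Step~4 its Fourier transform is integrable. Hence, for $0\leq t\leq T$,
\[
 \|n_xe^{-it\bK}n_y\|\leq\frac e{2\pi}\int\|n_x(\bK-E-i/T)^{-1}n_y\|\,dE\leq e^{2w-\mu|x-y|}.
\]
For $x=y$ the same bound follows from Theorem~\ref{thm:dil}. This proves \eqref{eq:goal2}, and with it the theorem.
\end{proof}

\appendix

\section{Two Auxiliary Estimates}

\begin{lemma}\label{lm:energy}
Assume (H1), (H2), $0<g\leq1$ and $|F|\leq1$. Let $U$ be an evolution with $k$ kicks, of any duration, of the Hamiltonian \eqref{eq:ham} restricted to $\{|x|\leq D\}$. Then
\[
 \big\|e^{\gamma H_f/8}\,U(\delta_0\otimes\Omega)\big\|\leq\exp\big(C(k+1)^2+C|F|D\big),
\]
where $C$ depends only on $d$, $\varrho$ and the constants in (H1).
\end{lemma}

\begin{proof}
Write the restricted Hamiltonian as $H=H_0+I$ with $H_0=H_f-F\cdot x$, and let $I(\tau)=e^{\tau H_0}Ie^{-\tau H_0}$. For imaginary $\tau$ and $0<\sigma\leq\gamma/4$ we have the Dyson series
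\[
 e^{\tau H}e^{-\tau H_0}e^{-\sigma H_f}=\sum_{n\geq0}\tau^n\int_{0\leq r_1\leq\dots\leq r_n\leq1}I(\tau r_1)\cdots I(\tau r_n)\,e^{-\sigma H_f}\,dr .
\]
We commute a factor $e^{-\sigma H_f/n}$ next to each $I(\tau r_j)$. For complex $\tau$ with $|\tau|\leq\gamma/2$ all form factors that arise are bounded by $e^{3\gamma\omega/4}|G|$, and the hopping terms remain bounded. By \eqref{eq:abound} the $n$th term has norm at most $(C\sqrt{n/\sigma})^n/n!$. So the series is analytic in this disk and bounded by $e^{C/\sigma}$.

We continue the identity analytically between vectors of compact spectral support for $H$ and $H_f$, respectively. Using it at $\tau\in[0,\gamma/2]$, and its adjoint at $-\tau$, we obtain
\begin{equation}\label{eq:compare}
 e^{-C/\sigma}\|e^{\tau H_0-\sigma H_f}\Psi\|\leq\|e^{\tau H}\Psi\|\leq e^{C/\sigma}\|e^{\tau H_0+\sigma H_f}\Psi\| .
\end{equation}
A kick $u$ commutes with $H_0$ and $H_f$, and
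\[
 (\tau-2\sigma)H_0+\sigma H_f=\tau H_0-\sigma H_f+2\sigma F\cdot x .
\]
Therefore, if $\tau\geq2\sigma$,
\[
 \|e^{(\tau-2\sigma)H}u\Psi\|\leq e^{C/\sigma+C\sigma|F|D}\,\|e^{\tau H}\Psi\| .
\]
Between two kicks $\|e^{\tau H}\Psi\|$ is conserved. Take $\sigma=\gamma/(8(k+1))$ and start with $\tau=\gamma/2$. Initially $\|e^{\tau H}(\delta_0\otimes\Omega)\|\leq e^{C/\sigma}$, by \eqref{eq:compare}. After $k$ kicks we still have $\tau\geq\gamma/4$, so that $\tau H_0-\sigma H_f\geq\gamma H_f/8-C|F|D$. The first inequality in \eqref{eq:compare} now gives the assertion.
\end{proof}

\begin{lemma}\label{lm:perc}
Let $D$ be an integer and $\mathcal G\subset\Z^d$ a random set. Suppose that each event $\{x\in\mathcal G\}$ has probability at least $1-D^{-2d}$ and depends only on the $v_y$ with $|y-x|\leq D$. Let $f(x)$ be the least number of steps within $\mathcal G$ on a nearest-neighbor path from $0$ to $x$. If $D$ is large enough, depending on $d$, then almost surely $|x|-2Df(x)$ is bounded from above.
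\end{lemma}

\begin{proof}
Tile $\Z^d$ by cubes of side $D$. Call a cube open if all sites within distance one of it are in $\mathcal G$, and closed otherwise. A cube is closed with probability at most $p=(D+2)^dD^{-2d}$. Cubes whose indices are congruent modulo $5$ are independent. Consider the self-avoiding chains of $n$ adjacent cubes that start at the cube containing $0$. The probability that one of them has at least $n/2$ closed cubes is at most $(4d)^np^{n/(2\cdot5^d)}$. For large $D$ this is summable. So almost surely all sufficiently long chains have at least $n/2$ open cubes.

The cubes visited by a path from $0$ to $x$ contain such a chain with $n\geq|x|/D$. Each open cube of this chain, except the first, is entered by a step within $\mathcal G$. Hence $f(x)\geq|x|/(2D)-1$ for large $|x|$.
\end{proof}

\section{Fock Space and Path Expansion}\label{sec:Fock}

\subsection{Notation}

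Let $\h=\ell^2(\Z^d)\otimes L^2(\R_+,d\omega)$, with the inner product antilinear in the first argument. In the symmetric Fock space $\F$ over $\h$ we denote by $\Omega$ the vacuum, by $a^*(h)$ and $a(h)$ the creation and annihilation operators, and by $H_f$ the second quantization of the multiplication by $\omega$. We use the standard bounds
\begin{equation}\label{eq:abound}
 \|a(h)\Psi\|\leq\|\omega^{-1/2}h\|\,\|H_f^{1/2}\Psi\|,\qquad
 \|a^*(h)\Psi\|\leq\|a(h)\Psi\|+\|h\|\,\|\Psi\| .
\end{equation}
The exponential vectors $\Ex(h)=e^{a^*(h)}\Omega$ are total in $\F$ and depend continuously on $h$. They satisfy $\sprod{\Ex(h')}{\Ex(h)}=e^{\sprod{h'}{h}}$ and $a(h')\Ex(h)=\sprod{h'}{h}\Ex(h)$.

The correlation function of one bath is
\begin{equation}\label{eq:cor}
 \Cor(\tau)=\sprod{G}{e^{-i\tau\omega}G}=\sprod{G^-}{e^{-i\tau\zeta\omega}G^+}=O\big((1+\tau)^{-s-1}\big),\qquad\tau\geq0 .
\end{equation}
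The second equality follows by rotating the contour from $\R_+$ to $\zeta\R_+$, and the bound then follows from (H1).

\subsection{The Field along a Path}

Let $A_x=\zeta H_f+a^*(G^+_{x,0})+a(G^-_{x,0})$ on the domain of $H_f$. By \eqref{eq:abound} the last two terms have relative bound zero, so $-iA_x$ generates a holomorphic semigroup. Differentiation shows that
\[
 e^{-itA_x}\Ex(h_0)=\exp\Big(-i\int_0^t\sprod{G^-_{x,0}}{h_r}\,dr\Big)\Ex(h_t),\qquad i\dot h_t=\zeta\omega h_t+G^+_{x,0},
\]
first for $h_0$ in the domain of $\omega$ and then, by continuity, in general. The semigroup $e^{-itK}$ of Section~\ref{sec:dil} is obtained from $\bigoplus_xe^{-itM_x}\otimes e^{-itA_x}$ by adding the bounded operator $-ig\Delta$ to the generator.

The Dyson series in $g\Delta$ gives, for an evolution of duration $t$, the absolutely convergent expansions
\begin{equation}\label{eq:paths}
 U=\int X_q\otimes Z_q\,dq,\qquad\hat U=\int X_q\otimes\hat Z_q\,dq .
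\end{equation}
The integrals run over the nearest-neighbor paths $q:[0,t]\to\Lambda$ with finitely many jumps, with counting measure for the sites and Lebesgue measure for the jump times. If $q$ has $n$ jumps, then $X_q$ is $(-ig)^n|\delta_{q(t)}\rangle\langle\delta_{q(0)}|$ times a unitary on $\Aux$, which is made of the groups $e^{-i\tau M_x}$ and the kicks. The operator $\hat Z_q$ is the ordered product of the semigroups $e^{-i\tau A_x}$ along $q$, and $Z_q$ is the unitary obtained for $\theta=0$. On finitely supported vectors the expansion of $U$ is also valid for $\Lambda=\Z^d$.

From the formula for $e^{-itA_x}$ and from \eqref{eq:cor},
\begin{multline}\label{eq:Z}
 \sprod{\Ex(h')}{\hat Z_q\Ex(h)}=\exp\Big(\sprod{h'}{e^{-it\zeta\omega}h}-S(q)\\
 -i\int_0^t\sprod{h'}{G^+_{q(t-r),r}}\,dr-i\int_0^t\sprod{G^-_{q(r),r}}{h}\,dr\Big),
\end{multline}
where
\[
 S(q)=\int_0^t\!\int_0^\tau\Cor(\tau-\tau')\,\delta_{q(\tau),q(\tau')}\,d\tau'\,d\tau .
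\]
The same formula with $\theta=0$ holds for $Z_q$.

\subsection{Pairs of Paths}

For two paths $q,q'$ on $[0,t]$, the case $\theta=0$ of \eqref{eq:Z} yields the influence functional \cite{FV}
\begin{multline}\label{eq:FV}
 \sprod{Z_{q'}\Ex(h')}{Z_q\Ex(h)}=\exp\Big(\sprod{h'}{h}-i\int_0^t\big[\xi(\tau,q(\tau))-\xi(\tau,q'(\tau))\big]d\tau\\
 -\int_0^t\!\int_0^\tau\mathcal I(\tau,\tau')\,d\tau'\,d\tau\Big),
\end{multline}
where $\xi(\tau,x)=\sprod{G_x}{e^{-i\tau\omega}h}+\sprod{e^{-i\tau\omega}h'}{G_x}$ and
\begin{align*}
 \mathcal I(\tau,\tau')={}&\Cor(\tau-\tau')\big(\delta_{q(\tau),q(\tau')}-\delta_{q'(\tau),q(\tau')}\big)\\
 &+\overline{\Cor(\tau-\tau')}\big(\delta_{q'(\tau),q'(\tau')}-\delta_{q(\tau),q'(\tau')}\big).
\end{align*}

\end{document}
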